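# On Teichmüller Maps and Connected Isentropes

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. The parameter polyhedron and its faces
3. Topological entropy and fixed points
4. Markings and extremal maps
5. The minimum and maximum principles
6. From vertices to connected isentropes

References

## §1. Introduction

Let $f$ be a piecewise monotone map of an interval into itself, and let $\ell(f^{\circ n})$ be the number of *laps*, or maximal intervals of monotonicity, of its $n$-th iterate. These numbers grow at an exponential rate $h(f)$, the *topological entropy*. As $f$ varies through a family, the level sets of $h$ are called *isentropes*. In the quadratic family the entropy is a monotone function of the critical value, so each isentrope is a point or an interval. (Compare [MTh], [Ts].) For families with more parameters, Milnor [M1] proposed connectedness of isentropes as the appropriate form of monotonicity. Milnor and Tresser [MTr, 9.4] proved it for the two families of real cubic maps.

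Their proof cuts the parameter triangle along *bones*, the curves on which a critical point is periodic, and matches the resulting cell structure with that of a piecewise linear model. It requires smoothness and transversality of bones, Thurston's uniqueness theorem, and Heckman's theorem [He] that no bone contains a closed loop. Levin, Shen and van Strien [LSvS] reproved one of the main steps by means of positive transversality. Gao [G] combined their method with density of hyperbolicity to exclude loops in a family of rational maps. Connectedness in every degree was established by Bruin and van Strien [BvS], and a much shorter proof was given by Kozlovski [K]. Both of these last proofs depend on the rigidity theorem for real polynomials [KSvS].

This paper gives a short proof that isentropes are connected, using no bones, no model family, no kneading theory, and neither rigidity nor density of hyperbolicity. The plan is as follows:

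> *Teichmüller's Theorem and Borsuk's Theorem*
>
> $\Longrightarrow$ *Minimum and Maximum Principles for Entropy*
>
> $\Longrightarrow$ *Connected Isentropes.*

To compare two polynomials $f$ and $g$, we mark finitely many dynamically corresponding points for each, and take the extremal quasiconformal map $\phi$ which matches the two lists. The critical values need not be marked, and the critical orbits may be infinite. Unless $f=g$, the map $\phi$ cannot carry the critical values of $f$ to those of $g$. The discrepancy is a vector which changes sign when $f$ and $g$ are interchanged. By Borsuk's theorem it must point in every direction as $g$ runs over the boundary of a region containing $f$. Thus there is one boundary map which folds more deeply than $f$, and another which folds less deeply.

Several ingredients are borrowed. The proof of 4.2 adapts Thurston's uniqueness argument for postcritically finite maps ([DH], [MTh]). The homotopy in 4.3 is the one commonly used to derive invariance of domain from Borsuk's theorem ([De, §4]). Counting fixed points of negative slope is a device from [MTh] and [MTr]. The absence of isolated local extrema of entropy was conjectured in [M1], and a maximum principle for the cells cut out by bones was deduced from Heckman's theorem in [MTr, 9.3].

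The degree plays no role in the argument, so we treat polynomials of any degree $m+1\ge 2$. The theorem of Milnor and Tresser is the case $m=2$. (As in [MTr], critical points may coalesce. The variant in [BvS] and [K, Theorem B], where degenerate critical points are excluded, is not considered here.)

§§2 and 3 fix notation and state the standard facts which will be used. The comparison of polynomials is carried out in §4. The two principles are proved in §5, and connectedness is deduced in §6.

## §2. The Parameter Polyhedron and its Faces

Let $I=[0,1]$, and fix a *shape*, that is, an alternating sequence of signs $\sigma_0,\dots,\sigma_m$. Put $v_0=0$ or $1$ according as $\sigma_0$ is $+$ or $-$, and put $v_{m+1}=1$ or $0$ according as $\sigma_m$ is $+$ or $-$. Our family consists of the real polynomials $f$ of degree $m+1$, with leading coefficient of sign $\sigma_m$, such that
$$f(I)\subset I,\qquad f(0)=v_0,\qquad f(1)=v_{m+1},$$
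and such that all $m$ critical points $c_1\le\dots\le c_m$ lie in $I$. When $m$ is odd we adjoin the constant map $v_0$, so that the family is compact in all cases. The critical values $v_i=f(c_i)$ form a point of the convex polyhedron
$$P=\{\,(v_1,\dots,v_m)\in I^m \;:\; \sigma_i(v_{i+1}-v_i)\ge 0 \text{ for } 1\le i<m\,\}.$$

**This correspondence is a homeomorphism from the family onto $P$.** Indeed, by a classical theorem of MacLane (see [EY, §3]), each point of $P$ is the list of critical values of a real polynomial of degree $m+1$, with real critical points and with leading coefficient of sign $\sigma_m$. This polynomial is unique up to precomposition with an increasing affine map. (For $m=2$ this is immediate from the normal form $\sigma_2(x^3-3a^2x)+b$ with $a\ge0$, whose critical values are $b\pm2\sigma_2a^3$.) It takes the value $v_0$ at just one point $\le c_1$, and the value $v_{m+1}$ at just one point $\ge c_m$. These points are distinct unless $v_0=\dots=v_{m+1}$, which is the case of the constant map, and we move them to $0$ and $1$. So the correspondence is a continuous bijection of compact spaces.

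We identify the family with $P$. For $m=2$ it is the parameter triangle of [MTr], up to an affine change of coordinates.

By a *face* $E$ we will mean a relatively open face of $P$, the interior of $P$ included. Note that $c_i=c_{i+1}$ exactly when $v_i=v_{i+1}$, for $0\le i\le m$, if we set $c_0=0$ and $c_{m+1}=1$. Hence on a face of positive dimension the distinct critical points move continuously and keep their multiplicities. Each of them either has value identically $0$ or $1$, or has value in the open interval $(0,1)$ throughout $E$. In the second case we call it *free*. The values
$$w_1(f),\ \dots,\ w_r(f)$$
at the free critical points are affine coordinates, identifying $E$ with an open subset of $\mathbb R^r$. At a vertex of $P$, every critical value is $0$ or $1$.

The *turning points* $t_1(f)<\dots<t_s(f)$ are the local extrema of $f$ in the interior of $I$. They cut $I$ into closed laps $J_0(f),\dots,J_s(f)$, on each of which $f$ is strictly monotone. The number of laps, and the direction of monotonicity on each, are constant on $E$. The turning points of $f^{\circ n}$ are the points $x$ such that $f^{\circ i}(x)$ is a turning point of $f$ for some $0\le i<n$.

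## §3. Topological Entropy and Fixed Points

We use three general facts about entropy. By Misiurewicz and Szlenk [MSz], every continuous piecewise monotone interval map satisfies
$$h(f)=\lim_{n\to\infty}\frac{\log\ell(f^{\circ n})}{n}=\inf_{n\geq 1}\frac{\log\ell(f^{\circ n})}{n} \tag{1}$$
and
$$h(f)\le\limsup_{k\to\infty}\frac{\log^+\#\mathrm{fix}(f^{\circ k})}{k}. \tag{2}$$
Also, $h$ is continuous on the space of $C^\infty$ interval maps, and therefore on $P$. (See [Mis] for lower semicontinuity, and [Y], [N] for upper semicontinuity.)

**Definition.** For a non-constant $f\in P$, let $\nu_k(f)$ be the number of fixed points of $f^{\circ k}$ in $I$ at which the derivative of $f^{\circ k}$ is $\le0$. Let $\nu_k^-(f)$ be the number at which it is $<0$.

> **Lemma 3.1.** *We have*
> $$h(f)=\limsup_{k\to\infty}\frac{\log^+\nu_k(f)}{k}=\limsup_{k\to\infty}\frac{\log^+\nu^-_k(f)}{k}.$$

**Proof.** By a theorem of Fatou, a polynomial of degree at least two has only a finite number $C$ of non-repelling periodic points [M2, §13]. A decreasing lap contains at most one fixed point, so
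$$\nu_k^-\le\nu_k\le\ell(f^{\circ k})+C.$$
Two adjacent fixed points cannot both have derivative $>1$, so
$$\#\mathrm{fix}(f^{\circ k})\le 2(\nu_k^-+C)+1.$$
Now apply (1) and (2). $\square$

**Remark 3.2.** Suppose that $g_\alpha\to g$, and that two distinct fixed points of $g_\alpha^{\circ k}$ tend to a common limit $y$. Then $(g^{\circ k})'(y)=1$ by Rolle's theorem. In particular, the points counted by $\nu_k$ cannot collide, so $\nu_k(g)\ge\limsup\nu_k(g_\alpha)$.

## §4. Markings and Extremal Maps

Consider two lists $0=x_0<\dots<x_N=1$ and $0=y_0<\dots<y_N=1$. Call an orientation preserving quasiconformal homeomorphism of $\mathbb C$ *admissible* if it commutes with complex conjugation and sends each $x_j$ to $y_j$. Such a map preserves the upper half-plane and restricts to an increasing homeomorphism of $I$.

> **Theorem 4.1 (Teichmüller).** *There is exactly one admissible map $\phi$ whose maximal dilatation is least. Either $\phi$ is the identity, or its Beltrami coefficient is $\kappa|q|/q$, where $0<\kappa<1$ and $q$ is a non-zero rational function with $q(z)=O(z^{-3})$ at infinity.*

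This is Teichmüller's mapping theorem for the upper half-plane with marked boundary points $x_0,\dots,x_N,\infty$, extended by reflection. (See [S].) The condition at infinity says that $q\,dz^2$ has at worst a simple pole there.

By uniqueness, interchanging the two lists replaces $\phi$ by $\phi^{-1}$. Furthermore, $\phi$ depends continuously on the lists. Nearby lists are related by admissible maps of dilatation close to one, so the least dilatation is continuous. Quasiconformal maps of bounded dilatation fixing $0,1,\infty$ form a compact family [A]. Hence every limit of extremal maps is extremal for the limiting lists, and uniqueness gives convergence.

For the rest of this section and the next, fix a face $E$ of dimension $r\ge1$. Closures and boundaries are taken in $E$.

**Definition.** A *marking* over a set $K\subset E$ is a list of continuous functions $0=x_0<x_1<\dots<x_N=1$ on $K$, such that each $x_j$ with $0<j<N$ satisfies a relation of one of the following two types:

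(a) $\;x_j(f)=t_i(f)$;

(b) $\;x_j(f)\in J_i(f)\;$ and $\;f(x_j(f))=x_k(f)$.

The type and the indices $i,k$ depend on $j$, but not on $f\in K$. For $f,g\in K$, we write $\phi_{f,g}$ for the extremal map carrying each $x_j(f)$ to $x_j(g)$.

> **Lemma 4.2.** *If $\phi_{f,g}(w_i(f))=w_i(g)$ for $i=1,\dots,r$, then $f=g$.*

**Proof.** Write $\phi=\phi_{f,g}$. Since $\phi$ fixes $0$ and $1$, it carries every critical value of $f$, free or not, to the corresponding critical value of $g$.

By the measurable Riemann mapping theorem [A], there is a unique quasiconformal homeomorphism $\psi$ of $\mathbb C$ which fixes $0$ and $1$ and has the same Beltrami coefficient as $\phi\circ f$. It commutes with conjugation, and it has the same maximal dilatation as $\phi$. The map $\phi\circ f\circ\psi^{-1}$ is holomorphic and proper of degree $m+1$, so it is a real polynomial. Since $\phi$ and $\psi$ are increasing on $\mathbb R$ and preserve $I$, this polynomial belongs to our family. It has the same critical values as $g$. By §2 it equals $g$, so
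$$g\circ\psi=\phi\circ f.$$

It follows that $\psi$ carries turning points and laps of $f$ to those of $g$. Thus $\psi(x_j(f))=x_j(g)$ for the points of type (a). For a point of type (b), both $\psi(x_j(f))$ and $x_j(g)$ lie in $J_i(g)$, and $g$ maps both to $x_k(g)$, so again they are equal. Therefore $\psi$ is admissible, and $\psi=\phi$ by the uniqueness in 4.1.

Suppose that $\phi$ is not the identity. The Beltrami coefficient of $\psi$ is $\kappa|\tilde q|/\tilde q$, where $\tilde q=(q\circ f)\,(f')^2$. Since $\psi=\phi$, the rational function $\tilde q/q$ is positive almost everywhere, hence constant. But if $q$ vanishes to order $e\ge3$ at infinity, then $\tilde q$ vanishes to order $e(m+1)-2m>e$. This is a contradiction. So $\phi=\psi$ is the identity, and $g=f$. $\square$

> **Lemma 4.3 (Comparison).** *Let $V\subset E$ be open with compact closure, and suppose that a marking over $\overline V$ is given. For any $f\in V$ and any signs $\epsilon_1,\dots,\epsilon_r$, there is a map $g\in\partial V$ with*
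> $$\epsilon_i\,\big(w_i(g)-\phi_{f,g}(w_i(f))\big)>0\qquad\text{for } i=1,\dots,r.$$

**Proof.** Define a continuous map $\Delta:\overline V\times\overline V\to\mathbb R^r$ by
$$\Delta_i(F,G)=\big[\,w_i(G)-\phi_{F,G}(w_i(F))\,\big]-\big[\,w_i(F)-\phi_{G,F}(w_i(G))\,\big].$$
Evidently $\Delta(G,F)=-\Delta(F,G)$. Since $\phi_{G,F}$ is the inverse of the increasing map $\phi_{F,G}$, the two brackets have opposite signs or both vanish. So $\Delta_i$ has the sign of the first bracket. By 4.2, $\Delta(F,G)=0$ only when $F=G$.

Thus the map $D(G)=\Delta(f,G)$ vanishes only at $f$, and its Brouwer degree about $0$ on $V$ equals its degree on a small ball centered at $f$. Using the affine coordinates on $E$, consider the homotopy
$$H_t(u)=\Delta(f-tu,\;f+u),\qquad 0\le t\le1,\quad |u|\le\rho,$$
with $\rho$ small. It has no zero with $u\ne0$. It joins $H_0(u)=D(f+u)$ to a map satisfying $H_1(-u)=-H_1(u)$. By Borsuk's theorem, an odd map with no zero on the boundary sphere has odd degree [De, §4]. Hence $D$ has non-zero degree on $V$.

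Let $\epsilon=(\epsilon_1,\dots,\epsilon_r)$. If $D(g)$ were never a positive multiple of $\epsilon$ for $g\in\partial V$, then $(1-t)D-t\epsilon$ would deform $D$ to a non-zero constant with no zero on $\partial V$. The degree would then be zero. So $D(g)$ is a positive multiple of $\epsilon$ for some $g\in\partial V$, as required. $\square$

Two choices of signs will be used. We say that $g$ is *deeper* than $f$ if $w_i(g)>\phi_{f,g}(w_i(f))$ at each free local maximum, and $w_i(g)<\phi_{f,g}(w_i(f))$ at each free local minimum. We say that $g$ is *shallower* than $f$ if all of these inequalities are reversed. (Nothing is required at a free critical point which is not a turning point.) By 4.3, **the boundary $\partial V$ contains a map deeper than $f$, and also a map shallower than $f$.**

## §5. The Minimum and Maximum Principles

> **Theorem 5.1.** *Let $U$ be an open subset of the face $E$, with compact closure in $E$. Then every $f\in U$ satisfies*
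> $$\min_{\partial U}h\;\le\;h(f)\;\le\;\max_{\partial U}h.$$

We prove the two inequalities by applying 4.3 to two different markings. In each case the main point is that the marked points cannot collide.

> **Lemma 5.2.** *For each $n\ge1$, the minimum of $\ell(g^{\circ n})$ over $g\in\overline U$ is attained on $\partial U$.*

**Proof.** Let $N$ be this minimum, attained at $f$, and suppose that it is not attained on $\partial U$. List $0$, $1$ and the turning points of $f^{\circ n}$ as $x_0<\dots<x_N$. Each turning point of $f$ satisfies a relation (a), and each other interior point of the list satisfies a relation (b).

Let $\Omega$ be the set of $g\in E$ for which there exist points $0=x_0<\dots<x_N=1$ satisfying these same relations. All turning points of $g$ then occur in the list. So each point of type (b) is interior to its lap, and it reaches a turning point in fewer than $n$ steps. Working backwards from the turning points, we see that the $x_j$ are determined by $g$, and that they persist and move continuously when $g$ is perturbed. Thus $\Omega$ is open and carries a marking. Put
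$$M=\{\,g\in\Omega\cap\overline U\;:\;\ell(g^{\circ n})=N\,\}.$$
Then $f\in M\subset U$. For $g\in M$, the interior marked points are all of the turning points of $g^{\circ n}$.

*The set $M$ is compact.* Let $g_\alpha\in M$ tend to $g\in\overline U$. Passing to a subsequence, the marked points tend to limits $y_0\le\dots\le y_N$, and $g^{\circ n}$ is monotone on each $[y_j,y_{j+1}]$. Since $\ell(g^{\circ n})\ge N$ by minimality, the $y_j$ are distinct and $\ell(g^{\circ n})=N$. The relations pass to the limit, so $g\in M$.

Choose an open set $V$ with $M\subset V\subset\overline V\subset\Omega\cap U$. By 4.3 there is a map $g\in\partial V$ which is shallower than $f$. Writing $\phi=\phi_{f,g}$, and recalling that $\phi$ fixes $0$ and $1$, we have
$$g(J_i(g))\subset\phi\big(f(J_i(f))\big)\qquad\text{for every lap.} \tag{3}$$

*For $1\le k\le n$, each turning point $y$ of $g^{\circ k}$ equals $\phi(x)$ for some turning point $x$ of $f^{\circ k}$.* This is clear when $y$ is a turning point of $g$, and in particular when $k=1$. Otherwise $y$ is interior to a lap $J_i(g)$, and $g(y)$ is a turning point of $g^{\circ(k-1)}$. By induction, $g(y)=\phi(x')$ for a turning point $x'$ of $f^{\circ(k-1)}$. By (3), $x'=f(x)$ for some $x$ interior to $J_i(f)$. This $x$ is a turning point of $f^{\circ k}$, so it is a marked point of type (b). Hence $\phi(x)\in J_i(g)$ and $g(\phi(x))=\phi(x')=g(y)$. It follows that $y=\phi(x)$.

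Thus $\ell(g^{\circ n})\le N$, so $g\in M\subset V$. This is impossible, since $V$ is open and $g\in\partial V$. $\square$

> **Lemma 5.3.** *For each $f\in U$ and each $n\ge1$, there is a map $g\in\partial U$ with $\nu_k(g)\ge\nu_k^-(f)$ for all $k\le n$.*

**Proof.** Consider the periodic orbits of $f$ in $I$ which have period at most $n$ and negative multiplier. They avoid the turning points. They also avoid $0$ and $1$, since a map of $I$ into itself cannot have negative derivative at a fixed endpoint. List their points as $x_1<\dots<x_{N-1}$, with periods $p_1,\dots,p_{N-1}$, and adjoin $x_0=0$ and $x_N=1$. Each interior point of the list satisfies a relation (b).

Let $\Omega$ be the set of $g\in E$ for which there exist points $0=x_0<\dots<x_N=1$ satisfying these same relations, with $x_1,\dots,x_{N-1}$ *interior* to their laps. For any $g\in E$, the points whose first $p_j$ iterates follow the closed laps prescribed for $x_j$ form an interval (possibly degenerate or empty) on which $g^{\circ p_j}$ is decreasing. This interval contains at most one fixed point of $g^{\circ p_j}$. So for $g\in\Omega$ the point $x_j(g)$ is unique, and
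$$(g^{\circ p_j})'(x_j(g))\le0. \tag{4}$$
By the implicit function theorem, $\Omega$ is open. If $g_\alpha\to g$ in $\overline\Omega$, then any limit of such fixed points is again such a fixed point. So by uniqueness the $x_j$ extend continuously to $\overline\Omega$, where they still satisfy (b) and (4).

*The marked points remain distinct on $\overline\Omega$.* Suppose that $g_\alpha\in\Omega$ tends to $g\in E$, and that $x_j(g)=x_{j'}(g)=y$, with $0<j<N$ and $j'\ne j$.

- If $0<j'<N$, let $p$ be the least common multiple of $p_j$ and $p_{j'}$. One of $p/p_j$ and $p/p_{j'}$ is odd, so $(g^{\circ p})'(y)\le0$ by (4).
- If $j'$ is $0$ or $N$, let $p=p_j$, so that again $(g^{\circ p})'(y)\le0$. The endpoint $y$ is fixed by $g_\alpha^{\circ p}$, since all maps in $P$ agree on $\{0,1\}$.

In either case two distinct fixed points of $g_\alpha^{\circ p}$ tend to $y$, contradicting 3.2.

We therefore have a marking over the closure of $V=\Omega\cap U$. By 4.3 there is a map $g\in\partial V$ which is deeper than $f$. Write $\phi=\phi_{f,g}$.

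*This map $g$ belongs to $\Omega$.* Otherwise some interior marked point $x_j(g)$ is an endpoint of its lap, hence a turning point $t_i(g)$. Suppose that it is a local maximum; the other case is symmetric. Its value is an interior marked point $x_k(g)$, so this turning point is free. Since $x_j(f)$ lies inside a lap of $f$ which ends at the local maximum $t_i(f)$, we have $x_k(f)<f(t_i(f))$. Then
$$x_k(g)=\phi(x_k(f))<\phi\big(f(t_i(f))\big)<g(t_i(g))=x_k(g),$$
which is absurd.

Since $g$ lies in $\Omega\cap\overline U$ but not in $V$, it lies in $\partial U$. Finally, for $k\le n$, each point counted by $\nu_k^-(f)$ is a marked point $x_j(f)$ such that $k/p_j$ is an odd integer. By (4), the corresponding point $x_j(g)$ is counted by $\nu_k(g)$. $\square$

**Proof of 5.1.** By 5.2 and (1), for every $n$ we have
$$\frac{\log\ell(f^{\circ n})}{n}\;\ge\;\min_{g\in\partial U}\frac{\log\ell(g^{\circ n})}{n}\;\ge\;\min_{\partial U}h.$$
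Letting $n\to\infty$ gives the first inequality.

For the second, let $g\in\partial U$ be an accumulation point of the maps provided by 5.3 as $n\to\infty$. By 3.2, $\nu_k(g)\ge\nu_k^-(f)$ for every $k$. Hence $h(g)\ge h(f)$ by 3.1. $\square$

## §6. From Vertices to Connected Isentropes

From here on, the only dynamical information needed is 5.1, the continuity of $h$, and the values of $h$ at the vertices of $P$.

> **Lemma 6.1.** *For every real number $a$, each of the subsets $\{h>a\}$ and $\{h<a\}$ of $P$ is connected or empty.*

**Proof.** We treat $\{h>a\}$. The other case is the same with the inequalities reversed.

*Every component $C$ of $\{h>a\}$ contains a vertex.* Note that $C$ is open in $P$ and closed in $\{h>a\}$. Let $E$ be a face of least dimension which meets $C$, and suppose that this dimension is positive. Choose $f\in C\cap E$ and a number $b$ with $a<b<h(f)$, and put
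$$U=C\cap E\cap\{h>b\}.$$
The closure of $U$ in $P$ lies in $C$. By the choice of $E$ it meets no face of lower dimension, so it is a compact subset of $E$. On the boundary of $U$ in $E$ we have $h=b<h(f)$, contradicting 5.1.

*The vertices with $h>a$ lie in a single component.* Apply 5.1 to subintervals exhausting an edge of $P$. By continuity, the entropy along the edge stays between its values at the two ends. So it suffices to show that the vertices with $h>a$ span a connected subgraph of the edge graph of $P$.

For $m=2$ this is evident, since the three vertices are pairwise adjacent. In general, consider the total variation
$$L=\sum_{i=0}^m\sigma_i(v_{i+1}-v_i),$$
which is an affine function on $P$. At a non-constant vertex $f$, every lap maps onto $I$, so $\ell(f^{\circ n})=L(f)^n$. Thus $h=\log^+L$ at every vertex, and the vertices in question are those at which $L$ exceeds some constant. As for any affine function on a convex polytope, a vertex at which $L$ is not maximal has a neighbor at which $L$ is larger. The vertices at which $L$ is maximal are those of a closed face, whose edge graph is connected. This proves the assertion. $\square$

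> **Main Theorem 6.2.** *For every degree and every shape, each isentrope $\{f\in P: h(f)=h_0\}$ is connected. In particular, this holds for both families of real cubic maps.*

**Proof.** Let $h_0$ be a value of $h$, and let $\delta>0$. The sets $A=\{h>h_0-\delta\}$ and $B=\{h<h_0+\delta\}$ are open in $P$, non-empty, and connected by 6.1. Their union is the convex set $P$. The Mayer–Vietoris sequence
$$0=H_1(P)\to\tilde H_0(A\cap B)\to\tilde H_0(A)\oplus\tilde H_0(B)=0$$
shows that $A\cap B=\{|h-h_0|<\delta\}$ is connected. As $\delta$ decreases to zero, the closures of these sets form a nested family of compact connected sets. Their intersection is therefore connected, and it is equal to $\{h=h_0\}$. $\square$

The sharper form of the cubic theorem, [MTr, 9.5], follows as well. A compact subset of the plane is *cellular* if it is the intersection of a sequence of closed topological disks, each contained in the interior of the one before.

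> **Corollary 6.3.** *In either cubic family every isentrope is cellular. If $0<h_0<\log3$, then the complement of $\{h=h_0\}$ in the parameter triangle has exactly two components.*

**Proof.** The entropies at the three vertices are $0$, $0$ and $\log3$, so the second statement follows from 6.1. Each of the sets $\{h<h_0\}$ and $\{h>h_0\}$, when non-empty, is connected and contains a vertex. Hence their union with $\mathbb R^2\smallsetminus P$ is connected. So the isentrope is a plane continuum with connected complement, and every such continuum is cellular. $\square$

## References

[A] L. V. Ahlfors, *Lectures on Quasiconformal Mappings*, second edition (Amer. Math. Soc., Providence, 2006).

[BvS] H. Bruin and S. van Strien, "Monotonicity of entropy for real multimodal maps", *J. Amer. Math. Soc.* **28** (2015) 1–61.

[De] K. Deimling, *Nonlinear Functional Analysis* (Springer, Berlin, 1985).

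[DH] A. Douady and J. H. Hubbard, "A proof of Thurston's topological characterization of rational functions", *Acta Math.* **171** (1993) 263–297.

[EY] A. Eremenko and P. Yuditskii, "Comb functions", *Contemp. Math.* **578** (2012) 99–118; arXiv:1109.1464.

[G] Y. Gao, "Monotonicity of entropy for unimodal real quadratic rational maps", arXiv:2009.03797.

[He] C. Heckman, *Monotonicity and the Construction of Quasiconformal Conjugacies in the Real Cubic Family*, Thesis, Stony Brook, 1996.

[K] O. Kozlovski, "On the structure of isentropes of real polynomials", *J. London Math. Soc.* **100** (2019) 159–182.

[KSvS] O. Kozlovski, W. Shen and S. van Strien, "Rigidity for real polynomials", *Annals of Math.* **165** (2007) 749–841.

[LSvS] G. Levin, W. Shen and S. van Strien, "Positive transversality via transfer operators and holomorphic motions with applications to monotonicity for interval maps", *Nonlinearity* **33** (2020) 3970–4012.

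[M1] J. Milnor, "Remarks on iterated cubic maps", *Experimental Math.* **1** (1992) 5–24.

[M2] J. Milnor, *Dynamics in One Complex Variable*, third edition (Princeton University Press, 2006).

[Mis] M. Misiurewicz, "Horseshoes for mappings of the interval", *Bull. Acad. Polon. Sci., Sér. Sci. Math.* **27** (1979) 167–169.

[MSz] M. Misiurewicz and W. Szlenk, "Entropy of piecewise monotone mappings", *Studia Math.* **67** (1980) 45–63.

[MTh] J. Milnor and W. Thurston, "On iterated maps of the interval", *Springer Lecture Notes* **1342** (1988) 465–563.

[MTr] J. Milnor and C. Tresser, "On entropy and monotonicity for real cubic maps", *Commun. Math. Phys.* **209** (2000) 123–178; arXiv:math/9809096.

[N] S. Newhouse, "Continuity properties of entropy", *Annals of Math.* **129** (1989) 215–235.

[S] K. Strebel, "The elementary cases in Teichmüller's mapping theorem", *Ann. Acad. Sci. Fenn. Ser. A I Math.* **15** (1990) 319–328.

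[Ts] M. Tsujii, "A simple proof for monotonicity of entropy in the quadratic family", *Ergodic Theory Dynam. Systems* **20** (2000) 925–933.

[Y] Y. Yomdin, "Volume growth and entropy", *Israel J. Math.* **57** (1987) 285–300.
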